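\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[authoryear,round]{natbib}
\usepackage[hidelinks]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\SC}{\operatorname{SC}}
\newcommand{\OPT}{\operatorname{OPT}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\title{Randomized strategy-proof location on networks:\\ the optimal ratio is two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A public facility is placed on a network by a lottery that depends on the
reported locations of $n$ participants. Choosing a report uniformly at random is
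strategy-proof, and its expected total distance is at most $2-2/n$ times the
optimum. Alon, Feldman, Procaccia and Tennenholtz left open in 2009 how much
better a randomized rule can do on general networks. We show that the constant
two cannot be improved. For every $n$ there is a finite network on which every
rule that is strategy-proof in expectation has ratio at least $2-O(n^{-1/3})$.
The best earlier lower bound known to us is $13/12$. The facility may be placed
at any point, and the conclusion survives small violations of
strategy-proofness. Random dictatorship is nevertheless not exactly optimal:
for each $n\geq3$, one rule beats $2-2/n$ on all compact metric spaces. The lower
bound adapts the transport of attainable menus introduced by Chen and Wang. We
prove a finite version that tolerates errors and use it to show that a truthful
rule rarely selects a compromise.
\end{abstract}

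\section{Introduction}\label{sec:intro}

A group that shares a facility would like it to be close to its members, but
only the members know where they are. When payments are unavailable, the choice
of the site must itself make honest reporting worthwhile. On a tree this costs
nothing, because a median is truthful and minimizes total distance. A single
cycle changes the picture. Deterministic truthful rules then give one
participant decisive power, and their loss grows in proportion to the
population.

Lotteries repair much of the damage. Random dictatorship, which selects the
report of a uniformly drawn participant, is truthful in every metric space and
comes within a factor $2-2/n$ of the least total distance. \citet{afpt2009}
proved this guarantee and left the corresponding lower bound open. Better rules
have since been found for circles and Euclidean spaces. For general networks,
the best lower bound we know is the value $13/12$ that \citet{meir2019} obtained
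for three participants. The question is whether some truthful rule guarantees a
constant below two on every network.

We show that none does. For each population size we construct a finite network
on which every strategy-proof lottery rule has ratio at least $2-O(n^{-1/3})$.
The rule may be tailored to the network, may treat participants unequally, and
may use interior points of edges. The bound still tends to two if a lie is
allowed to reduce a participant's cost by a vanishing fraction. The same
construction gives the optimal constant for every $\ell_\gamma$ norm of the
distances and for the least-squares objective.

The exact value $2-2/n$, on the other hand, is not the answer for any $n\geq3$.
Under random dictatorship a liar loses an amount proportional to the size of the
lie. That margin can be spent on occasionally choosing a nearly optimal site. We
give a rule of this kind that works on every compact metric space.

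The same margin is the main obstacle to a lower bound. Because a participant's
own location is a feasible outcome, the rule can reward that participant without
distinguishing among the others. The classical random-dictatorship theorems have
no such outcomes, and their conclusions fail here. A proof must therefore
tolerate errors in the incentive constraints. It must also allow the rule to
concentrate those errors on whichever participants the proof is examining.

Our starting point is an idea of \citet{chenwang2026}. When two participants
value a common outcome linearly, that outcome is the gradient of both of their
indirect utilities. This forces a relation between attainable menus along the
segment joining the two reports. Information can then be carried from profiles
of near agreement to profiles of sharp disagreement. We prove a finite
inequality of this type with explicit errors.

To apply it, we pair each compromise between two participants with a much larger
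set of sites that favor the first, and with another such set that favors the
second. Near agreement, the compromise can be made indistinguishable from one of
these sets, so it receives little probability. Transport carries this bound to
the profile where the compromise is needed. Perturbing many disjoint pairs at
once prevents the rule from concentrating its rewards. Finally, a site that
improves substantially on random dictatorship is a compromise for a fixed
fraction of all pairs, so such sites are rarely chosen.

\subsection{Related literature}\label{sec:literature}

The closest results are those of \citet{afpt2009} and \citet{meir2019}, within
the program of approximation without money of \citet{pt2013}. The deterministic
obstruction on cycles comes from \citet{schummervohra2002}. Meir obtains
randomized lower bounds by linear programming. He also gives a three-person rule
that is strategy-proof in every metric space and dominates random dictatorship,
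although its worst-case ratio remains $4/3$. On a circle, \citet{rd2025} achieve
$7/4$. For the maximum distance, a lower bound approaching two was already known
on trees \citep{afpt2009}. That construction cannot serve for total distance,
where trees admit an optimal truthful rule.

Euclidean geometry allows constants below two. The coordinate-wise median has
ratio below $1.55$ in every dimension \citep{gravinjia2025}, and its uniform
guarantee is optimal among deterministic rules \citep{jia2026}. Randomized rules
in the plane are studied by \citet{clw2026}. For the least-squares objective on
lines and trees, see \citet{feldmanwilf2013}.

A different model confines the facility to a set of candidates that need not
contain the participants' locations. The tight constant there is three
\citep{mamr2011,ffg2016}. Those lower bounds rely on the confinement, since
random dictatorship achieves two without it. They belong to the tradition of the
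random-dictatorship theorems of \citet{gibbard1977} and \citet{hylland1980}.
Our Lemma~\ref{lem:compromise} is a quantitative statement in that tradition,
with efficiency replaced by bounds at two profiles. Averaging a rule over
relabelings, and concealing a good alternative among many others, are familiar
devices in lower bounds for cardinal voting \citep{frm2014,bdg2018}.

The analysis of menus goes back to the option sets of \citet{barberapeleg1990}.
\citet{chenwang2026} add the transport step and use it to prove dictatorship for
deterministic unanimous rules on the boundary of a strictly convex body. They do
not consider approximation. Their transport is an identity between
distributional derivatives and requires exact linear incentives.
Lemma~\ref{lem:transport} is an integrated counterpart, which we prove directly.

The rule in Proposition~\ref{prop:upper} combines two known ideas. Mixing a
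nearly truthful rule with one that punishes lies is the method of
\citet{nst2012}. Averaging optimizers over random linear objectives is the
construction that makes the Steiner point of a convex body depend on the body in
a Lipschitz manner \citep{schneider2014}.

\section{Model and result}\label{sec:model}

Let $(X,d)$ be a compact metric space and let $N=\{1,\ldots,n\}$. A \emph{finite
network} is the space obtained from a finite connected graph with positive edge
lengths by treating each edge as an interval and using shortest-path distance.
Participant $i$ has a location $x_i\in X$, and $x=(x_1,\ldots,x_n)$ is a profile.

A \emph{lottery} is a Borel probability measure $\mu$ on $X$. Put
\[
 d(x_i,\mu)=\int d(x_i,y)\,\mu(dy),\qquad
 \SC(x,\mu)=\sum_{i\in N}d(x_i,\mu),\qquad
 \OPT(x)=\min_{y\in X}\sum_{i\in N}d(x_i,y).
\]
A \emph{rule} $F$ assigns a lottery to each profile. Its \emph{ratio} is the
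infimum of the numbers $\rho\geq1$ such that $\SC(x,F(x))\leq\rho\OPT(x)$ for
every $x$.

\begin{definition}\label{def:sp}
For $\varepsilon\geq0$, a rule is \emph{$\varepsilon$-strategy-proof} if
\[
 d(x_i,F(x))\leq(1+\varepsilon)\,d(x_i,F(x_i',x_{-i}))
\]
for all $x\in X^n$, $i\in N$ and $x_i'\in X$. It is \emph{strategy-proof} if this
holds with $\varepsilon=0$.
\end{definition}

This is strategy-proofness in expectation. The rule need not be a mixture of
deterministic strategy-proof rules.

\begin{theorem}[Randomized location on networks]\label{thm:main}
There is an absolute constant $c$ with the following property. For every
$n\geq2$ and $\varepsilon\geq0$, there is a finite network on which every
$\varepsilon$-strategy-proof rule for $n$ participants has ratio at least
\[
                 2-c\,\bigl(n^{-1/3}+\varepsilon^{1/6}\bigr).
\]
There is also a finite metric space with this property.
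\end{theorem}

The matching upper bound is the guarantee of random dictatorship. If $y$ is
optimal, the expected total distance of that rule is
\begin{equation}\label{eq:rd}
 \frac1n\sum_{i\ne j}d(x_i,x_j)
 \leq\frac1n\sum_{i\ne j}\bigl[d(x_i,y)+d(x_j,y)\bigr]
 =\Bigl(2-\frac2n\Bigr)\OPT(x).
\end{equation}
Two is therefore the best constant that strategy-proof rules can guarantee over
all networks and populations.

The network need not grow with the population, and total distance is not
special. For another objective, define the ratio in the same way, by comparing
its expectation under the rule with its minimum over $X$.

\begin{corollary}\label{cor:norms}
For each $\delta\in(0,1)$ there is one finite network on which the following
holds for all sufficiently large $n$. Every strategy-proof rule has ratio at
least $2-\delta$ for the $\ell_\gamma$ norm of the distances, for each
$1\leq\gamma\leq\infty$. It has ratio at least $(2-\delta)^\gamma$ for the sum of
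their $\gamma$th powers, for each $1\leq\gamma<\infty$. Random dictatorship has
ratios at most $2$ and $2^\gamma$, respectively, on every compact metric space.
\end{corollary}

In particular, the optimal constant for least squares on general networks is
four. Appendix~\ref{app:consequences} proves the corollary.

The next result shows that the lower bound in Theorem~\ref{thm:main} cannot be
replaced by $2-2/n$. For a profile $x$ and weights $w\in[1,4/3]^n$, let $y_x(w)$
minimize $\sum_iw_id(x_i,y)$ over $y\in X$. Since $X$ is compact and the
objective is continuous, we may choose $y_x$ to be a Borel function of $w$. Let
$G(x)$ be the law of $y_x(w)$ when $w$ is uniform on $[1,4/3]^n$.

\begin{proposition}\label{prop:upper}
Let $n\geq3$. Consider the rule that selects each participant's report with
probability $8/(8n+1)$ and draws from $G(x)$ with probability $1/(8n+1)$. On
every compact metric space it is strategy-proof, and its ratio is at most
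\[
 2-\frac2n-\frac{5n-12}{6n(8n+1)}\leq2-\frac2n-\frac1{50n}.
\]
\end{proposition}

\begin{proof}
The function $h_x(w)=\min_y\sum_iw_id(x_i,y)$ is concave and Lipschitz, and
$(d(x_i,y_x(w)))_{i\in N}$ is a supergradient at $w$. For fixed $w_{-i}$, the
number $d(x_i,y_x(w))$ therefore equals $\partial h_x/\partial w_i$ at almost
every $w_i$. Integrating over $w_i$ gives
\[
 d(x_i,G(x))=3\,\E\bigl[h_x(4/3,w_{-i})-h_x(1,w_{-i})\bigr].
\]
Let $x'=(x_i',x_{-i})$ and $\delta=d(x_i,x_i')$. Since
$|h_x(w)-h_{x'}(w)|\leq w_i\delta$, we obtain
\[
 d(x_i,G(x))\leq d(x_i',G(x'))+7\delta\leq d(x_i,G(x'))+8\delta .
\]
The lie thus gains at most $8\delta/(8n+1)$ through $G$. It loses exactly that
amount through the event that $i$'s own report is selected, and it changes
nothing else. Hence the rule is strategy-proof.

The weights are at least one and have mean $7/6$, so
$\SC(x,G(x))\leq\E h_x(w)\leq\frac76\OPT(x)$. By \eqref{eq:rd}, the ratio is at
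most $[8n(2-2/n)+7/6]/(8n+1)$, which is the first stated expression. Finally,
$(5n-12)/(48n+6)$ increases with $n$ and equals $1/50$ at $n=3$.
\end{proof}

\section{Proof}\label{sec:proof}

We begin with two participants, then build a finite metric space for the whole
population, and pass to a network last. The four lemmas are proved in the
appendices. Throughout, $k\geq30$ is an integer and
\[
               K=k^3,\qquad \eta=K^{-2},\qquad \lambda=1-1/k .
\]

\subsection{Menus and transport}

Two participants have types in the square $S=[0,1]^2$, equipped with the maximum
norm. A point of $S$ has coordinates $(s,r)$. We describe an outcome by the
utility it gives to each type. That utility has an affine part, common to both
participants, and a small individual part.

\begin{definition}\label{def:planar}
Let $S_0\subset S$ be finite. A \emph{planar rule} on $S_0$ assigns the following
to each pair of reports $(p,q)\in S_0^2$:
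\begin{itemize}
\item an affine function $L_{pq}:S\to[-1/2,1/2]$ whose coefficient of $r$,
written $\phi(p,q)$, is nonnegative;
\item a number $\pi(p,q)\geq0$ and two functions
$R^1_{pq},R^2_{pq}:S\to[0,\pi(p,q)]$, each Lipschitz with constant $\pi(p,q)$.
\end{itemize}
The envelopes $U(p,q)=L_{pq}(p)+R^1_{pq}(p)$ and
$V(p,q)=L_{pq}(q)+R^2_{pq}(q)$ must satisfy
\begin{align}
 U(p',q)&\geq L_{pq}(p')+R^1_{pq}(p')-\eta,\label{eq:ic1}\\
 V(p,q')&\geq L_{pq}(q')+R^2_{pq}(q')-\eta\label{eq:ic2}
\end{align}
for all $p,p',q,q'\in S_0$.
\end{definition}

In the application, $s$ measures which of two sides a type favors, and $r$ is its
value for a compromise. Up to a factor of two, $\phi$ is the probability of a
compromise. The number $\pi$ is the probability that the facility is placed in
the home region of one of the two participants.

The envelope $U(\cdot,q)$ records the value of the first participant's menu when
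the second reports $q$. We compare the menus at $q$ and $q'$ while moving the
first type toward $q$. Put
\[
 p_t=\frac{p+tq}{1+t},\qquad
 \mathcal T=\{mk/K:m=0,1,\ldots,K\}.
\]
Let $\nu_{p,q,q'}$ be the law of $(p_t,z)$ when $t$ is uniform on $\mathcal T$
and $z$ is independently uniform on $\{q,q'\}$.

\begin{lemma}\label{lem:transport}
Suppose $S_0$ contains distinct points $q,q'$ and all $p_t$ with
$t\in\mathcal T$. Then every planar rule on $S_0$ satisfies
\[
 U(p,q)-U(p,q')\leq(k+1)\bigl[U(p_k,q)-U(p_k,q')\bigr]
       +k\Bigl(12\int\pi\,d\nu_{p,q,q'}+\frac6K\Bigr).
\]
\end{lemma}

To see the reason, ignore the errors. The slope of
$t\mapsto(1+t)U(p_t,z)$ is the utility that type $q$ derives from the outcome at
$(p_t,z)$. By the \emph{second} participant's incentive constraint, this slope is
largest when $z=q$. Integration compares the two menus at $p$ with the same menus
at $p_k$, which is close to $q$. Appendix~\ref{app:transport} carries this out
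with finite sums.

We use the lemma along two segments. Name the points
\begin{gather*}
 p^-=(1,0),\qquad p^*=(1,\lambda),\qquad p^+=(1,1),\\
 q^-=(0,0),\qquad q^*=(0,\lambda),\qquad q^+=(0,1),\\
 z^-=\frac{p^-+kq^-}{k+1}=\Bigl(\frac1{k+1},0\Bigr),\qquad
 z^+=\frac{p^++kq^*}{k+1}=\Bigl(\frac1{k+1},\frac k{k+1}\Bigr).
\end{gather*}
The points $p^+$ and $q^-$ lie on the line $r=s$. The points $z^+$ and $q^+$ lie
on the line $r=1-s$.

\begin{lemma}\label{lem:compromise}
There are a finite set $S_0\subset S$ containing these eight points and a
probability measure $\nu$ on $S_0^2$, both depending only on $k$, with the
following property. If a planar rule on $S_0$ satisfies
\begin{equation}\label{eq:ties}
        \phi(p^+,q^-)\leq1/K,\qquad \phi(z^+,q^+)\leq1/K,
\end{equation}
then
\[
        \phi(p^*,q^*)\leq k^2\Bigl(72\int\pi\,d\nu+\frac{14}K\Bigr).
\]
\end{lemma}

The proof is in Appendix~\ref{app:plane}. It matters that $\nu$ does not depend
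on the rule, because we will draw the reports of other pairs from the same law.
Fix $S_0$ and $\nu$ from now on.

\subsection{Hidden compromises}

Let $n\geq K$. A \emph{pattern} is a vector $w\in\{0,1,\ldots,16\}^n$ with
$\sum_iw_i\leq2n$. For each pattern create $K^{|\{i:w_i=0\}|}$ \emph{sites}. Let
$C$ be the set of all sites, and write $w(a)$ for the pattern of $a\in C$. A
\emph{valuation} is a vector in $[0,1]^C$. The base valuation of participant $i$
is
\[
 u^i_a=g(w_i(a)),\qquad\text{where}\quad
 g(0)=0,\quad g(\ell)=\lambda^{16-\ell}\quad(1\leq\ell\leq16).
\]
Every positive value of $g$ is at least $\lambda^{15}\geq1-15/k\geq1/2$.

The \emph{compromises} between distinct participants $i$ and $j$ are the sites in
\[
          C_{ij}=\{a\in C:1\leq w_i(a)=w_j(a)\leq15\}.
\]
For $(s,r)\in S$ define a valuation by
\begin{equation}\label{eq:tau}
 \tau_{ij}(s,r)_a=
 \begin{cases}
   r\,g(w_i(a)+1),&a\in C_{ij},\\
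   s\,u^i_a+(1-s)\,u^j_a,&a\notin C_{ij}.
 \end{cases}
\end{equation}
The map $\tau_{ij}$ is affine and is $1$-Lipschitz for the maximum norms. Its
value at $a$ depends on $a$ only through $w_i(a)$ and $w_j(a)$. Since
$\lambda g(\ell+1)=g(\ell)$ for $1\leq\ell\leq15$,
\begin{equation}\label{eq:base}
             \tau_{ij}(p^*)=u^i,\qquad \tau_{ij}(q^*)=u^j .
\end{equation}

Let $\Gamma$ be the finite set of all numbers $\tau_{ij}(p)_a$ with $i\ne j$,
$p\in S_0$ and $a\in C$. Give participant $i$ the \emph{home region}
$M_i=\{i\}\times\Gamma^C$, and set $M=C\cup M_1\cup\dots\cup M_n$. Define
symmetric distances by
\[
 d\bigl((i,u),a\bigr)=3-2u_a,\qquad
 d\bigl((i,u),(i,u')\bigr)=2\|u-u'\|_\infty ,
\]
and put every other pair of distinct points at distance $2$.

\begin{lemma}\label{lem:metric}
The space $(M,d)$ is a metric space of diameter at most $3$. Every permutation of
$C$ extends to an isometry of $M$ by permuting the coordinates of valuations. For
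every lottery $\mu$ on $M$,
\begin{equation}\label{eq:utility}
 1-\tfrac12d\bigl((i,u),\mu\bigr)
 =\sum_{a\in C}\mu(a)\bigl(u_a-\tfrac12\bigr)
  +\sum_{u'\in\Gamma^C}\mu(i,u')\bigl(1-\|u-u'\|_\infty\bigr).
\end{equation}
\end{lemma}

Call a rule on $M$ \emph{nearly truthful} if no unilateral lie reduces the liar's
expected distance by more than $\eta$. Call it \emph{neutral} if it commutes with
the isometries in Lemma~\ref{lem:metric}.

An \emph{arrangement} is a collection of disjoint ordered pairs of participants,
each carrying a label in $S_0^2$. It determines a profile as follows. In a pair
$(i,j)$ labeled $(p,q)$, participant $i$ is located at $(i,\tau_{ij}(p))$ and
participant $j$ at $(j,\tau_{ij}(q))$. An unpaired participant $l$ is located at
$(l,u^l)$.

\begin{lemma}\label{lem:pair}
Let $F$ be neutral and nearly truthful. Fix an arrangement and two participants
$i\ne j$ whom it leaves unpaired. Let $\mu$ be the lottery chosen at its profile,
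and let $\mu_{pq}$ be the lottery chosen after the pair $(i,j)$ is added with
label $(p,q)$. Then
\[
 \mu(C_{ij})\leq2k^2\Bigl(72\int\mu_{pq}(M_i\cup M_j)\,d\nu(p,q)
                               +\frac{14}K\Bigr).
\]
\end{lemma}

Appendix~\ref{app:geometry} proves both lemmas. The two sums in
\eqref{eq:utility} supply the common and individual parts of a planar rule. The
numbers of sites supply \eqref{eq:ties}. When both labels lie on $r=s$, or both
lie on $r=1-s$, no participant distinguishes the sites of a compromise pattern
from those of another pattern with $K$ times as many sites.

\subsection{Finite populations}

If only one pair were perturbed, the rule could place all its probability in that
pair's home regions, and Lemma~\ref{lem:pair} would say nothing. We therefore
perturb a fixed fraction of the population in the same random way.

\begin{proposition}\label{prop:finite}
Let $k\geq30$, $n\geq k^3$ and $c_0=1.2\cdot10^6$. For every nearly truthful rule
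$F$ on $M$ there are a profile $x$ and a site $a^*$ such that
\[
 \max_{i\in N}d(x_i,a^*)\leq1+\frac{30}k,\qquad
 \SC(x,F(x))\geq n\Bigl(2-\frac{c_0}k\Bigr).
\]
\end{proposition}

\begin{proof}
Let $\bar F(x)$ be the average of $\sigma^{-1}F(\sigma x)$ over all permutations
$\sigma$ of $C$. This rule is neutral and nearly truthful, and
$\SC(x,\bar F(x))$ is the average of $\SC(\sigma x,F(\sigma x))$. If $(x,a^*)$
works for $\bar F$, then some $(\sigma x,\sigma a^*)$ works for $F$. We may
therefore assume that $F$ is neutral.

Put $t=\lfloor n/16\rfloor$. Draw uniformly a sequence of $t+1$ disjoint ordered
pairs $(i_0,j_0),\ldots,(i_t,j_t)$. Independently, give the pairs independent
labels with law $\nu$. Let $\hat x$ be the profile of this arrangement, and let
$x$ be the profile obtained by omitting pair $0$. Write $\mu=F(x)$.

The labeled pairs are exchangeable, and $\hat x$ does not depend on their order.
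Their home regions are disjoint. Hence
\[
 \E\bigl[F(\hat x)(M_{i_0}\cup M_{j_0})\bigr]\leq\frac1{t+1}\leq\frac{16}K .
\]
Condition on everything except the label of pair $0$, apply
Lemma~\ref{lem:pair}, and take expectations. This gives
\begin{equation}\label{eq:pair-average}
 \E\bigl[\mu(C_{i_0j_0})\bigr]\leq\frac{2k^2(72\cdot16+14)}K=\frac{2332}k .
\end{equation}

Now condition on the labeled pairs $1,\ldots,t$. This fixes $x$ and $\mu$, and it
leaves $(i_0,j_0)$ uniform among the ordered pairs of distinct unpaired
participants. Let $P$ be the set of sites whose total distance at $x$ is less
than $2n$, and take $a\in P$. The participants' values for $a$ sum to more than
$n/2$, so more than $n/2$ of them are positive. At most $2t\leq n/8$ participants
are paired. At most $n/8$ have $w_l(a)=16$, because $\sum_lw_l(a)\leq2n$. Thus
some number $m>n/4$ of unpaired participants have $1\leq w_l(a)\leq15$.

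Let $m_\ell$ of them have $w_l(a)=\ell$. By the Cauchy--Schwarz inequality and
$m\geq30$, the number of ordered pairs of unpaired participants for which $a$ is
a compromise is
\[
 \sum_{\ell=1}^{15}m_\ell(m_\ell-1)\geq\frac{m^2}{15}-m
       \geq\frac{m^2}{30}\geq\frac{n^2}{480}.
\]
Each $a\in P$ therefore lies in $C_{i_0j_0}$ with conditional probability at
least $1/480$. Together with \eqref{eq:pair-average}, this yields
\[
                     \E[\mu(P)]\leq\frac{480\cdot2332}k .
\]

A site in $P$ has total distance at least $n$, and any other site has total
distance at least $2n$. A point of a home region has total distance at least
$2n-2$, since each participant is located in his or her own region. Consequently
\[
 \E\bigl[\SC(x,\mu)\bigr]\geq2n-2-n\,\E[\mu(P)]\geq n(2-c_0/k).
\]
Fix an arrangement whose profile $x$ attains this bound.

It remains to find $a^*$. Let $w_l=2$ when $l$ is the first member of one of the
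$t$ pairs, and let $w_l=1$ otherwise. This is a pattern; let $a^*$ be one of its
sites. It is not a compromise for any of the $t$ pairs. By \eqref{eq:tau}, every
participant's value for it is a convex combination of $g(1)$ and $g(2)$, and so
is at least $1-15/k$. Every participant is therefore within $1+30/k$ of $a^*$.
\end{proof}

\subsection{Networks}

Joining the points of $M$ by edges would create new outcomes that
\eqref{eq:utility} does not describe. We instead use a network in which every
point is nearly equivalent to a lottery on $M$.

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
Let $k=\lfloor\min\{n^{1/3},(8\varepsilon)^{-1/6}\}\rfloor$, omitting the second
term if $\varepsilon=0$. If $k<30$, the claimed bound is trivial once $c$ is
large enough. Suppose $k\geq30$. Then $n\geq K$ and $4\varepsilon\leq\eta/2$.

Put $J=6k^6$, and let $X$ be the network with vertex set $M^J$. Two vertices are
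joined if they differ in exactly one coordinate. If the differing entries are $b$
and $b'$, the edge has length $d(b,b')/J$. By the triangle inequality in each
coordinate, the distance between vertices $v$ and $v'$ is
$J^{-1}\sum_{m=1}^Jd(v_m,v'_m)$. We identify $M$ isometrically with the constant
tuples.

Each point $y\in X$ is within $3/(2J)=\eta/4$ of a vertex. Choose a nearest
vertex, breaking ties by a fixed order, and let $\xi_y$ be the lottery on $M$
that selects a uniformly random coordinate of that vertex. Then
\begin{equation}\label{eq:rounding}
      |d(b,y)-d(b,\xi_y)|\leq\eta/4\qquad(b\in M,\ y\in X).
\end{equation}
In particular, $d(b,y)\leq4$.

Let $F$ be $\varepsilon$-strategy-proof on $X$. Define a rule $F'$ on $M$ by
drawing $y$ from $F(x)$ and then drawing from $\xi_y$. Under $F$, a participant
located in $M$ gains at most $4\varepsilon\leq\eta/2$ by lying. By
\eqref{eq:rounding}, the gain under $F'$ is at most $\eta$.
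Proposition~\ref{prop:finite} applies to $F'$. Using \eqref{eq:rounding} once
more, we obtain $x\in M^n$ and $a^*\in M$ with
\begin{equation}\label{eq:network}
 \max_{i\in N}d(x_i,a^*)\leq1+\frac{30}k,\qquad
 \SC(x,F(x))\geq n\Bigl(2-\frac{c_0+1}k\Bigr).
\end{equation}
The ratio of $F$ is therefore at least
\[
       \frac{2-(c_0+1)/k}{1+30/k}\geq2-\frac{c_0+61}k .
\]
Since $1/k\leq2\max\{n^{-1/3},(8\varepsilon)^{1/6}\}$, the assertion for networks
follows. An $\varepsilon$-strategy-proof rule on $M$ itself is nearly truthful,
because $3\varepsilon\leq\eta$. Proposition~\ref{prop:finite} thus gives the
assertion for finite metric spaces directly.
\end{proof}

\section{Conclusion}

No strategy-proof lottery rule guarantees a constant below two on all networks,
so random dictatorship is asymptotically optimal. For every $n\geq3$ its
guarantee can still be improved. If $\rho_n$ is the supremum, over finite
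networks, of the infimum of the ratios of strategy-proof rules for $n$
participants, then
\[
        2-c\,n^{-1/3}\leq\rho_n\leq2-\frac2n-\frac1{50n}\qquad(n\geq3).
\]

We have not determined the exact order of $2-\rho_n$. Our constant $c$ is large,
so the lower bound adds nothing for small populations. The networks are also very
large, and the argument does not determine the optimal ratio on the circle or on
planar networks.

\clearpage
\appendix
\begin{center}
 {\Large\bfseries Appendices}
\end{center}

\section{Envelopes and transport}\label{app:transport}

\begin{proof}[Proof of Lemma~\ref{lem:transport}]
For $z\in\{q,q'\}$ and $t\in\mathcal T$, put
\[
 W_z(t)=(1+t)U(p_t,z),\qquad b_z(t)=L_{p_tz}(q),\qquad
 \pi_z(t)=\pi(p_t,z).
\]
Fix $t,t'\in\mathcal T$, and abbreviate $L=L_{p_tz}$ and $R=R^1_{p_tz}$. We have
$(1+t')p_{t'}=(1+t)p_t+(t'-t)q$. Since $L$ is affine,
\[
        (1+t')L(p_{t'})=(1+t)L(p_t)+(t'-t)\,b_z(t).
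\]
The same identity gives $(1+t')(p_{t'}-p_t)=(t'-t)(q-p_t)$, and this vector has
norm at most $|t'-t|$. The two bounds on $R$ then imply
\begin{align*}
 \bigl|(1+t')R(p_{t'})-(1+t)R(p_t)\bigr|
 &\leq|t'-t|\,R(p_t)+(1+t')\bigl|R(p_{t'})-R(p_t)\bigr|\\
 &\leq2|t'-t|\,\pi_z(t).
\end{align*}
Apply \eqref{eq:ic1} to true type $p_{t'}$ and report $p_t$, and multiply by
$1+t'\leq k+1$. The result is
\begin{equation}\label{eq:step}
 W_z(t')\geq W_z(t)+(t'-t)\,b_z(t)-2|t'-t|\,\pi_z(t)-(k+1)\eta .
\end{equation}

Write $\Delta=k/K$ and $t_m=m\Delta$. For $z=q$, sum \eqref{eq:step} over the
steps $(t,t')=(t_m,t_{m+1})$. For $z=q'$, sum it over the steps
$(t,t')=(t_m,t_{m-1})$. We obtain
\begin{align}
 W_q(k)-W_q(0)&\geq\Delta\sum_{m=0}^{K-1}
      \bigl[b_q(t_m)-2\pi_q(t_m)\bigr]-K(k+1)\eta,\label{eq:forward}\\
 W_{q'}(k)-W_{q'}(0)&\leq\Delta\sum_{m=1}^{K}
      \bigl[b_{q'}(t_m)+2\pi_{q'}(t_m)\bigr]+K(k+1)\eta.\label{eq:backward}
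\end{align}
Next apply \eqref{eq:ic2} to true type $q$ and report $q'$, with the first report
held at $p_t$. Since $0\leq R^2\leq\pi$,
\[
                  b_q(t)\geq b_{q'}(t)-\pi_q(t)-\eta .
\]
Insert this in \eqref{eq:forward} and subtract \eqref{eq:backward}. The terms in
$b_{q'}$ cancel except for $\Delta[b_{q'}(0)-b_{q'}(k)]$, which is at least
$-\Delta$. Thus
\begin{align*}
 W_q(0)-W_{q'}(0)\leq{}&W_q(k)-W_{q'}(k)
   +3\Delta\sum_{m=0}^K\bigl[\pi_q(t_m)+\pi_{q'}(t_m)\bigr]\\
  &+\Delta+\bigl[2K(k+1)+k\bigr]\eta .
\end{align*}
The sum equals $2(K+1)\int\pi\,d\nu_{p,q,q'}$, and $6\Delta(K+1)\leq12k$. The
second line is at most $k/K+5Kk\eta=6k/K$. Substituting the definition of $W_z$
proves the lemma.
\end{proof}

\section{Planar compromise}\label{app:plane}

\begin{proof}[Proof of Lemma~\ref{lem:compromise}]
Let $\nu^+=\nu_{p^+,q^*,q^-}$ and $\nu^-=\nu_{p^-,q^-,q^*}$. Let $\nu^0$ be
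uniform on the six pairs
\[
 (p^*,q^*),\quad(p^-,q^*),\quad(p^+,q^-),\quad
 (z^-,q^-),\quad(z^+,q^*),\quad(z^+,q^+).
\]
Put $\nu=(\nu^++\nu^-+\nu^0)/3$, and let $S_0$ consist of all points that occur
in a pair in the support of $\nu$. Write $I^+,I^-,I^0$ for the integrals of $\pi$
against the three measures.

For $q\in\{q^-,q^*\}$ define
\[
 A(q)=U(p^+,q)-U(p^-,q),\qquad B(q)=U(z^+,q)-U(z^-,q).
\]
Apply Lemma~\ref{lem:transport} to $(p,q,q')=(p^+,q^*,q^-)$, for which
$p_k=z^+$. Apply it also to $(p,q,q')=(p^-,q^-,q^*)$, for which $p_k=z^-$. The
sum of the two inequalities is
\begin{equation}\label{eq:two-segments}
 A(q^*)\leq A(q^-)+(k+1)\bigl[B(q^*)-B(q^-)\bigr]
           +12k\bigl(I^++I^-+1/K\bigr).
\end{equation}

We now estimate the four differences. If $p=(s,r)$ and $p'=(s,r')$ have the same
first coordinate, then \eqref{eq:ic1} gives
\begin{equation}\label{eq:vertical}
        U(p',q)-U(p,q)\geq(r'-r)\,\phi(p,q)-\pi(p,q)-\eta .
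\end{equation}
Use this at $q^*$ with $(p,p')=(p^-,p^*)$ and with $(p,p')=(p^*,p^+)$. Since
$\phi\geq0$ and $1-\lambda=1/k$,
\begin{equation}\label{eq:a-star}
        A(q^*)\geq\phi(p^*,q^*)/k-\pi(p^*,q^*)-\pi(p^-,q^*)-2\eta .
\end{equation}
Three further uses of \eqref{eq:vertical}, with $(p,p')$ equal to $(p^+,p^-)$,
$(z^-,z^+)$ and $(z^+,z^-)$, give
\begin{align}
 A(q^-)&\leq\phi(p^+,q^-)+\pi(p^+,q^-)+\eta,\label{eq:a-minus}\\
 -B(q^-)&\leq\pi(z^-,q^-)+\eta,\label{eq:b-minus}\\
 B(q^*)&\leq\phi(z^+,q^*)+\pi(z^+,q^*)+\eta.\label{eq:b-star}
\end{align}

To bound $\phi(z^+,q^*)$, compare the second participant's types $q^*$ and $q^+$.
They differ by $1/k$ in the coordinate $r$. By \eqref{eq:ic2} and the Lipschitz
bound on $R^2$,
\begin{align*}
 V(z^+,q^+)-V(z^+,q^*)&\geq\bigl[\phi(z^+,q^*)-\pi(z^+,q^*)\bigr]/k-\eta,\\
 V(z^+,q^*)-V(z^+,q^+)&\geq-\bigl[\phi(z^+,q^+)+\pi(z^+,q^+)\bigr]/k-\eta .
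\end{align*}
Adding these yields
\begin{equation}\label{eq:monotone}
 \phi(z^+,q^*)\leq\phi(z^+,q^+)+\pi(z^+,q^*)+\pi(z^+,q^+)+2k\eta .
\end{equation}

Substitute \eqref{eq:a-star}--\eqref{eq:monotone} and the hypothesis
\eqref{eq:ties} into \eqref{eq:two-segments}. The individual values of $\pi$ that
appear are those at the six pairs supporting $\nu^0$. Each has coefficient at
most $2(k+1)\leq4k$, so together they contribute at most $24kI^0$. Hence
\[
 \frac{\phi(p^*,q^*)}k\leq24kI^0+12k(I^++I^-)+\frac{13k+2}K
                         +\bigl[3+2(k+1)^2\bigr]\eta .
\]
For $k\geq30$ the last bracket is at most $K$, so the last term is at most $1/K$.
Also $I^0+I^++I^-=3\int\pi\,d\nu$. The right side is therefore at most
$k\,(72\int\pi\,d\nu+14/K)$.
\end{proof}

\section{Geometry and symmetry}\label{app:geometry}

\begin{proof}[Proof of Lemma~\ref{lem:metric}]
All distances are at most $3$. We check $d(b,b'')\leq d(b,b')+d(b',b'')$ for
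distinct points $b,b',b''$.

Suppose first that $b'$ shares a home region with one of the other two points. By
symmetry, take $b=(i,u)$ and $b'=(i,u')$. If $b''\in M_i$, the claim is the
triangle inequality for the maximum norm. If $b''=a\in C$, it follows from
$|u_a-u'_a|\leq\|u-u'\|_\infty$. If $b''$ lies in another home region, then
$d(b,b'')=d(b',b'')$.

In the remaining case both terms on the right are at least $1$, which settles the
claim when $d(b,b'')\leq2$. If $d(b,b'')>2$, then one endpoint is a site and the
other lies in a home region. The point $b'$ is either another site or a point of
another home region. One term on the right then equals $2$, and the sum is at
least $3$.

Relabeling the sites and the coordinates of all valuations by the same
permutation preserves each formula for $d$. Finally, $1-\frac12d((i,u),b)$ equals
$u_a-\frac12$ when $b=a\in C$, equals $1-\|u-u'\|_\infty$ when $b=(i,u')$, and
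vanishes on the other home regions. Taking expectations gives
\eqref{eq:utility}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
Write $\tau=\tau_{ij}$. For $(p,q)\in S_0^2$ and $v\in S$, define
\begin{align*}
 L_{pq}(v)&=\sum_{a\in C}\mu_{pq}(a)\bigl(\tau(v)_a-\tfrac12\bigr),\\
 R^1_{pq}(v)&=\sum_{u'\in\Gamma^C}\mu_{pq}(i,u')
                   \bigl(1-\|\tau(v)-u'\|_\infty\bigr).
\end{align*}
Define $R^2_{pq}$ in the same way with $(j,u')$ in place of $(i,u')$, and put
$\pi(p,q)=\mu_{pq}(M_i\cup M_j)$. The map $\tau$ is affine, $1$-Lipschitz and
takes values in $[0,1]^C$. These functions therefore have the properties listed
in Definition~\ref{def:planar}. Near truthfulness and \eqref{eq:utility} give
\eqref{eq:ic1} and \eqref{eq:ic2}. By \eqref{eq:tau},
\[
       \phi(p,q)=\sum_{a\in C_{ij}}\mu_{pq}(a)\,g(w_i(a)+1),
\]
and hence
\begin{equation}\label{eq:phi-probability}
       \tfrac12\mu_{pq}(C_{ij})\leq\phi(p,q)\leq\mu_{pq}(C_{ij}).
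\end{equation}

We verify \eqref{eq:ties}. Let $w$ be a pattern with $w_i=w_j=\ell$ and
$1\leq\ell\leq15$. Form $w'$ by changing $(w_i,w_j)$ to $(\ell+1,0)$. This does
not increase the sum of the coordinates, so $w'$ is a pattern. It has one more
zero than $w$, and thus $K$ times as many sites. None of its sites lies in
$C_{ij}$, and the map $w\mapsto w'$ is injective.

Consider the profile with label $(p^+,q^-)$. The valuation $\tau(s,r)$ equals
$r\,g(\ell+1)$ on the sites of $w$ and $s\,g(\ell+1)$ on the sites of $w'$. These
values agree at both $p^+$ and $q^-$. Every other participant, paired or not, has
a valuation that depends only on coordinates of the pattern other than $i$ and
$j$. Transposing any two sites with patterns in $\{w,w'\}$ therefore fixes the
profile. By neutrality, all these sites receive the same probability. The total
probability of pattern $w$ is thus $1/K$ times that of pattern $w'$. Summing over
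$w$ gives $\mu_{p^+q^-}(C_{ij})\leq1/K$.

For the label $(z^+,q^+)$, change $(w_i,w_j)$ to $(0,\ell+1)$ instead. On the new
pattern $\tau(s,r)$ equals $(1-s)\,g(\ell+1)$, and both $z^+$ and $q^+$ satisfy
$r=1-s$. The same argument gives $\mu_{z^+q^+}(C_{ij})\leq1/K$. With
\eqref{eq:phi-probability}, this proves \eqref{eq:ties}.

By \eqref{eq:base}, adding the pair $(i,j)$ with label $(p^*,q^*)$ leaves the
profile unchanged. Therefore $\mu(C_{ij})=\mu_{p^*q^*}(C_{ij})\leq2\phi(p^*,q^*)$,
and Lemma~\ref{lem:compromise} completes the proof.
\end{proof}

\section{Consequences}\label{app:consequences}

\begin{proof}[Proof of Corollary~\ref{cor:norms}]
Choose $k$ so large that $(c_0+61)/k<\delta$. Let $X$ be the network constructed
in the proof of Theorem~\ref{thm:main} for $K=k^3$ participants and
$\varepsilon=0$. For $n\geq K$, put $m=\lfloor n/K\rfloor$ and divide $N$ into
$K$ blocks, each of size $m$ or $m+1$.

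Given a strategy-proof rule for $n$ participants, define a rule for $K$
participants by copying the $i$th report to every member of block $i$. The new
rule is strategy-proof. Indeed, change the reports in one block from the true
location to a false one, a member at a time. Each step is a unilateral lie by a
participant with that same true location, so no step reduces the expected
distance to it. This is the standard merging argument, which
\citet{chenwang2026} also use.

Apply \eqref{eq:network} to the new rule and copy the resulting profile to the
blocks. All $n$ participants are then within $\beta=1+30/k$ of one point, while
their average expected distance to the facility is at least
\[
             \alpha=\frac m{m+1}\Bigl(2-\frac{c_0+1}k\Bigr).
\]
For all sufficiently large $n$ we have $\alpha/\beta\geq2-\delta$.

Let $D$ be the random vector of distances to the facility. The power-mean
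inequality gives $\E\|D\|_\gamma\geq n^{1/\gamma}\alpha$, whereas the optimal
norm is at most $n^{1/\gamma}\beta$. Here $n^{1/\infty}=1$. For finite $\gamma$,
Jensen's inequality gives $\E\sum_iD_i^\gamma\geq n\alpha^\gamma$, whereas the
optimal sum is at most $n\beta^\gamma$. This proves the lower bounds.

For the upper bounds, let $r_i$ be the distance from $x_i$ to an optimal point.
When participant $j$ is the dictator, $D_i\leq r_i+r_j$ for every $i$. Hence
\[
 \E\|D\|_\gamma\leq\|r\|_\gamma+n^{1/\gamma}\cdot\frac1n\sum_jr_j
               \leq2\|r\|_\gamma .
\]
For finite $\gamma$, convexity gives
\[
 \E\sum_iD_i^\gamma\leq\frac1n\sum_{i,j}2^{\gamma-1}(r_i^\gamma+r_j^\gamma)
                   =2^\gamma\sum_ir_i^\gamma .\qedhere
\]
\end{proof}

\end{document}
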